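\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage{xcolor,enumitem,thmtools,thm-restate}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{nosep, topsep=1ex}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}[1]{\tilde{O}(#1)}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\mm}[1]{\langle #1 \rangle}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}

\title{2-Approximate All Pairs Shortest Paths in $n^2\,\mathrm{polylog}\,n$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

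\begin{document}
\maketitle

\begin{abstract}
Dor, Halperin and Zwick showed that approximating all pairs shortest paths (APSP) in an unweighted undirected graph with any stretch below $2$ is as hard as Boolean matrix multiplication. It has since been open whether stretch $2$ can be achieved in $\tO{n^2}$ time, that is, within a polylogarithmic factor of the output size. Saha and Ye, and independently Dory et al., obtained $\tO{n^{2.032}}$ time. Recent bounds on rectangular matrix multiplication lower this to $n^{2+o(1)}$. Gupta and Shandilya reach $\tO{n^2}$ time with a randomized algorithm, but only for pairs whose distance exceeds a large constant.

We settle the question with a deterministic algorithm that computes a $2$-approximation for all pairs in $O(n^2 \log^{O(1)} n)$ time. It rests on two new results on matrix products. First, for every constant $\mu<1/2$, an $n\times n^\mu$ matrix can be multiplied by an $n^\mu\times n$ matrix in $\tO{n^2}$ time. Polylogarithmic overhead was previously known up to $\mu\approx 0.172$, by Coppersmith's algorithm of 1982. Second, for a constant $\eps>0$, an $n\times n$ matrix with $n^{3/2+\eps}$ nonzero entries can be multiplied by a dense $n\times n^{1/2+\eps}$ matrix in $O(n^{2-\eps})$ time.
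\end{abstract}

\tableofcontents

\section{Introduction}

How accurately can all distances in a graph be estimated in about the time needed to write them down? Let $G=(V,E)$ be an unweighted undirected graph with $n$ vertices, $m$ edges and distance function $\delta$. An $(\alpha,\beta)$-approximation of APSP is a table $\hat\delta$ with $\delta(u,v)\le\hat\delta(u,v)\le\alpha\delta(u,v)+\beta$ for every pair $u,v$. Throughout this paper, $\tilde O$ hides polylogarithmic factors and nothing larger.

Dor, Halperin and Zwick \cite{DHZ00} proved that a $(2-\gamma,0)$-approximation, for any $\gamma>0$, would compute Boolean matrix products. On the other hand, a $(2,1)$-approximation takes only $\tO{n^2}$ time \cite{BGS05,BK07,BK10}. Removing the additive $1$ has turned out to be difficult. The $\tO{n^{7/3}}$ bound of \cite{DHZ00} for a $(2,0)$-approximation was first improved by Deng et al.\ \cite{DKR22}, and then to $\tO{n^{9/4}}$ by Roditty \cite{Rod23}. Saha and Ye \cite{SY24}, and independently Dory et al.\ \cite{DFK24}, used rectangular matrix multiplication to obtain a randomized $\tO{n^{2.032}}$ time algorithm. Saha and Ye also gave a deterministic $\tO{n^{2.073}}$ time algorithm.

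Later work has approached $\tO{n^2}$ from two sides. One line keeps the running time and excuses close pairs. Gupta \cite{Gup25} obtains stretch $2$ for distances $\Omega(\log\log n)$, and Gupta and Shandilya \cite{GS26} do so for distances above a constant, roughly $906$. The other line keeps all pairs and speeds up the matrix product. After OpenAI's proof that $\omega\le 9/4$ \cite{Ope26}, Uzna\'nski \cite{Uzn26} showed that the product of an $n\times\sqrt n$ and a $\sqrt n\times n$ matrix has exponent $2$. As Saggi and Sapir \cite{SS26} observe, the algorithms of \cite{SY24,DFK24} then run in $n^{2+o(1)}$ time. Their randomized subroutine has also been derandomized \cite{KRQV26}. To our knowledge, $n^{2+o(1)}$ is the best bound known for all pairs. This leaves the question emphasized in \cite{Gup25,GS26}.

\begin{center}{\it Is there an $\tO{n^2}$ time $(2,0)$-approximation for all pairs of vertices?}\end{center}

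The $o(1)$ is inherited from the definition of a matrix multiplication exponent as an infimum. Exponent $2$ gives time $O(n^{2+\gamma})$ for each $\gamma>0$, and does not imply a polylogarithmic overhead. As far as we know, the widest product known to take $\tO{n^2}$ time is still that of Coppersmith \cite{Cop82}, with inner dimension about $n^{0.172}$. A recent preprint \cite{Thin26} removes the logarithms from the rank bound below this threshold.

\begin{center}{\it Can wider matrices be multiplied with only polylogarithmic overhead?}\end{center}

There is a second obstacle. To run in $\tO{n^2}$ time, the algorithms of \cite{SY24,DFK24} need inner dimension $\sqrt n$ up to logarithmic factors. This is exactly the endpoint of Uzna\'nski's range, and Amanov, van den Berg and Zuiddam \cite{ABZ26} prove a barrier to extending the range with the same operations.

\subsection{Our Contributions}

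We answer both questions positively.

\subsubsection{Multiplicative Approximation (Section \ref{sec:apsp})}

\begin{restatable}{theorem}{mainthm}\label{thm:main}
Given an unweighted undirected graph on $n$ vertices, Algorithm \ref{alg:main} deterministically computes in $\tO{n^2}$ time estimates satisfying
\[
\delta(u,v)\le\hat\delta(u,v)\le\delta(u,v)+2\lfloor\delta(u,v)/2\rfloor\le 2\delta(u,v)
\qquad\text{for all }u,v\in V.
\]
\end{restatable}

The running time is optimal up to polylogarithmic factors, since the output has $n^2$ entries. Table \ref{tbl:compare} compares it with earlier bounds. The gain over \cite{SY24} is polynomial, while the gain over $n^{2+o(1)}$ is necessarily subpolynomial. The algorithm is algebraic, and the power of $\log n$ is a very large absolute constant that we do not compute.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
\multicolumn{4}{|c|}{$(2,0)$-Approximation on Unweighted Undirected Graphs}\\
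\hline
Work & Time & Pairs covered & Deterministic\\
\hline
\cite{DHZ00} & $\tO{n^{7/3}}$ & all & yes\\
\cite{Rod23} & $\tO{n^{9/4}}$ & all & yes\\
\cite{SY24} & $\tO{n^{2.073}}$ & all & yes\\
\cite{SY24,DFK24} & $\tO{n^{2.032}}$ & all & no\\
the same with \cite{Uzn26}, see \cite{SS26} & $n^{2+o(1)}$ & all & with \cite{KRQV26}\\
\hline
\cite{Gup25} & $\tO{n^2}$ & $\delta=\Omega(\log\log n)$ & no\\
\cite{GS26} & $\tO{n^2}$ & $\delta\ge$ a constant & no\\
\hline
Theorem \ref{thm:main} & $\tO{n^2}$ & all & yes\\
\hline
\end{tabular}
\caption{Running times on dense graphs.}
\label{tbl:compare}
\end{table}

\subsubsection{Rectangular Products with Polylogarithmic Overhead (Section \ref{sec:rect})}

We raise Coppersmith's $0.172$ to every constant below $1/2$.

\begin{restatable}{theorem}{rectthm}\label{thm:rect}
For every constant $0<\mu<1/2$, there is a deterministic algorithm that multiplies an $n\times\lceil n^\mu\rceil$ matrix by an $\lceil n^\mu\rceil\times n$ matrix, with integer entries of $O(\log n)$ bits, in $\tO{n^2}$ time.
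\end{restatable}

The proof builds on the constructions of \cite{Ope26}, and the corresponding statement about exponents is due to \cite{Uzn26}. What is new is a version of the argument that loses only polylogarithmic factors. Its key step is Lemma \ref{lem:separate}.

\subsubsection{Sparse Products past the Square Root (Section \ref{sec:sparse})}

Theorem \ref{thm:rect} stops short of $\mu=1/2$. The next theorem makes the endpoint unnecessary. It speeds up the other half of the shortest path algorithm, at the point where the naive product takes $n^2$ time.

\begin{restatable}{theorem}{sparsethm}\label{thm:sparse}
Let $\eps=10^{-6}$. There is a deterministic algorithm that multiplies an $n\times n$ matrix, given as a list of at most $n^{3/2+\eps}$ nonzero entries, by a matrix with $n$ rows and at most $n^{1/2+\eps}$ columns in $O(n^{2-\eps})$ time. All entries are integers of $O(\log n)$ bits.
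\end{restatable}

The proof combines the technique of Alman and Vassilevska Williams \cite{AV26} for thin products with the fact that Uzna\'nski's bound has slope zero at $1/2$.

\subsection{Other Related Work}

Several papers reprove $\omega\le9/4$ constructively or through a notion of tensor value. See Pass \cite{Pas26}, Li \cite{Li26}, and Do\u{g}an et al.\ \cite{DLSW26}, who also describe work of Filmus and of Shpilka. Definition \ref{def:value} is in the same spirit, with the added requirement that no outputs are wasted.

Alman and Vassilevska Williams \cite{AV26} compute a sparse set of entries of an $n\times D\times n$ product in subquadratic time, for $D$ up to about $n^{0.12}$. Majdoddin \cite{Maj26} extends this to about $n^{0.172}$. Theorem \ref{thm:sparse} treats the transposed problem for $D$ slightly above $\sqrt n$, and needs a much sparser set than they do.

For combinatorial algorithms, the best bound for stretch $2$ remains $\tO{n^{9/4}}$. For polynomially bounded integer weights it is $O(n^{2.172})$ \cite{SS26}. We do not improve either bound.

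\section{Preliminaries}

We work on a word RAM with $O(\log n)$-bit words, and assume that $n$ exceeds a suitable constant. For a subgraph $G'$ of $G$, we write $\delta(G',u,v)$ for the distance in $G'$. We write $[a]=\{0,\dots,a-1\}$.

\begin{lemma}[Greedy hitting set, see \cite{ACIM99,SY24}]\label{lem:hit}
Given at most $n$ subsets of $V$, each of size at least $s$, a set of $O((n\log n)/s)$ vertices that meets all of them can be found deterministically in $\tO{n^2}$ time.
\end{lemma}

\begin{lemma}[\cite{DHZ00}]\label{lem:dhz}
For an integer $R=O(\log n)$, a $(1,R)$-approximation of APSP in an unweighted undirected graph can be computed deterministically in $\tO{n^2}$ time.
\end{lemma}

Let $\omega(a,b,c)$ be the exponent, over $\Q$, of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. It is symmetric in its three arguments (see \cite{LR83}). If $\omega(a,b,c)<\gamma$, then recursion on one fixed bilinear identity with rational coefficients computes such products in $O(n^\gamma)$ operations. This works over $\F_p$ for all sufficiently large primes $p$. The next theorem is used only in Section \ref{sec:sparse}.

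\begin{theorem}[\cite{Uzn26}, see also \cite{ABZ26}]\label{thm:uzn}
Over every field of characteristic zero, $\omega(1,k,1)\le 1+k+\frac1{4k}$ for $\frac12\le k\le1$. In particular, $\omega(1,1,\frac12+t)\le2+2t^2$ for $0\le t\le\frac12$.
\end{theorem}

The entries of our matrix products have absolute value $n^{O(1)}$. By Chinese remaindering, it suffices to compute them modulo a constant number of primes in $(n,2n]$, which a sieve finds in $\tO{n}$ time. We therefore prove Theorems \ref{thm:rect} and \ref{thm:sparse} over $\F_p$ for one such prime.

\section{A Deterministic \texorpdfstring{$(2,0)$}{(2,0)}-Approximation}\label{sec:apsp}

In this section we derive the main theorem from Theorems \ref{thm:rect} and \ref{thm:sparse}.

\mainthm*

\paragraph{High Level Overview}
Lemma \ref{lem:dhz} handles distances above $R$. As in \cite{SY24,DFK24}, we divide the other shortest paths according to whether they visit a vertex of degree at least $\Delta$. If so, the path passes next to one of $\tO{n/\Delta}$ dominating vertices, and a product with that inner dimension gives additive error $2$. This is Phase 1, which is taken from those papers.

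Phase 2 handles the low degree paths with a variant of the algorithm of Baswana and Kavitha \cite{BK10}. Suppose that $\delta(u,v)=d$, and consider the larger of the two balls of radius $\lfloor d/2\rfloor$ around $u$ and $v$. We can afford a detour through any vertex of this ball. If the ball has fewer than $n/\Delta$ vertices, then its center can examine all edges leaving it, and thereby reach the other ball. Otherwise the ball contains one of $\tO{\Delta}$ sources, from which we search the entire low degree graph.

Searching from these sources one at a time costs $\tO{n\Delta^2}$, which forces $\Delta=\tO{\sqrt n}$. We run the searches simultaneously using Theorem \ref{thm:sparse}. This allows $\Delta$ to be polynomially larger than $\sqrt n$, and brings Phase 1 within the range of Theorem \ref{thm:rect}.

\paragraph{Algorithm}
Let $\eps=10^{-6}$, $\Delta=\lceil n^{(1+\eps)/2}\rceil$ and $k=\lceil\log_2(n/\Delta)\rceil$. Let $G'=(V',E')$ be the subgraph induced by the vertices of degree less than $\Delta$, and let $\delta'$ be its distance function.

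For each $u\in V'$, we run breadth first search (BFS) from $u$ in $G'$ until $2^k$ vertices have been \emph{scanned}, meaning that their adjacency lists have been read, or until the search ends. For $0\le i\le k$, let $L_i(u)$ consist of the first $2^i$ vertices scanned, or all of them if there are fewer. Let $L^+(u)$ consist of the scanned vertices and their neighbors in $G'$. The search determines $\delta'(u,b)$ for every $b\in L^+(u)$.

To \emph{offer} a number to a pair $u,v$ means to replace both $\hat\delta(u,v)$ and $\hat\delta(v,u)$ by that number wherever it is smaller. The minimum of an empty set is $\infty$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{An unweighted undirected graph $G=(V,E)$}
\Output{A $(2,0)$-approximation $\hat\delta$}
\BlankLine
\textcolor{blue}{Phase 0: Long Paths and Single Edges}\;
Initialize $\hat\delta$ by Lemma \ref{lem:dhz}. Offer $0$ to each pair $u,u$ and $1$ to each edge\;
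\textcolor{blue}{Phase 1: Paths through a High Degree Vertex}\;
\For{$t=\Delta,2\Delta,4\Delta,\dots$ with $t\le n$}{
  $G_t\gets$ the graph on $V$ of all edges with an endpoint of degree less than $2t$\;
  $W_t\gets$ a hitting set for the neighborhoods of the vertices of degree at least $t$\;
  Run BFS in $G_t$ from every $w\in W_t$\;
  For $0\le i\le R+1$, let $Q_i\in\{0,1\}^{V\times W_t}$ indicate $\delta(G_t,u,w)\le i$\;
  For $0\le i,j\le R+1$, offer $i+j$ to all pairs with $(Q_iQ_j^{\top})[u,v]\ne0$\label{line:high}\;
}
\textcolor{blue}{Phase 2: Paths in $G'$}\;
Compute the sets $L_i(u)$ and $L^+(u)$ for all $u\in V'$\;
\For{$0\le i\le k$}{
  $A_i\gets$ a hitting set in $V'$ for those sets $L_i(u)$ that have size $2^i$\;
  For each such $u$, choose a pivot $\pi_i(u)\in A_i\cap L_i(u)$\;
  \eIf{$i=k$}{
    $Y_i[w,v]\gets\delta'(w,v)$ if this is at most $2R$, and $\infty$ otherwise, for $w\in A_i$, $v\in V'$\label{line:search}\;
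  }{
    $X_i[w,b]\gets\min\{\delta'(w,u)+\delta'(u,b):\pi_i(u)=w,\ b\in L^+(u)\}$ for $w\in A_i$, $b\in V'$\;
    $Y_i[w,v]\gets\min\{X_i[w,b]+\delta'(b,v):b\in L_{i+1}(v)\}$ for $w\in A_i$, $v\in V'$\;
  }
  Offer $\delta'(u,\pi_i(u))+Y_i[\pi_i(u),v]$ to all $u,v\in V'$ for which $\pi_i(u)$ is defined\label{line:low}\;
}
\caption{\textsc{Quadratic2ApproxAPSP}$(G)$}\label{alg:main}
\end{algorithm}

\paragraph{Correctness}
\begin{proof}
Every finite number offered to a pair is at least the length of some walk between its vertices. Hence $\hat\delta\ge\delta$. For the upper bound, let $P$ be a shortest path from $u$ to $v$, let $d$ be its length, and put $r=\lfloor d/2\rfloor$. Phase 0 is exact if $d\le1$. If $d>R$, its error is at most $R\le d-1\le2r$. So assume $2\le d\le R$.

\medskip\noindent\textbf{Case 1: $P$ has a vertex of degree at least $\Delta$.}
Let $z$ be a vertex of largest degree on $P$, and take the iteration with $t\le\deg(z)<2t$. Some $w\in W_t$ is adjacent to $z$. The graph $G_t$ contains $P$ and the edge $zw$. Thus $i=\delta(G_t,u,w)$ and $j=\delta(G_t,v,w)$ are both at most $R+1$, and Line \ref{line:high} offers $i+j\le d+2\le d+2r$.

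\medskip\noindent\textbf{Case 2: $P$ lies in $G'$.}
Now $\delta'(u,v)=d$. Let $B(x,r)$ be the set of vertices within distance $r$ of $x$ in $G'$. Since offers are symmetric, we may assume $|B(u,r)|\ge|B(v,r)|$. Let $i\le k$ be the largest integer with $2^i\le|B(u,r)|$. BFS scans vertices in order of distance, so $L_i(u)$ has size $2^i$ and lies in $B(u,r)$. Therefore $w=\pi_i(u)$ is defined and $\delta'(u,w)\le r$. We claim that $Y_i[w,v]\le r+d$.

If $i=k$, this holds because $\delta'(w,v)\le r+d\le2R$. If $i<k$, both balls have fewer than $2^{i+1}\le2^k$ vertices. Then $B(v,r)\subseteq L_{i+1}(v)$. Also, all of $B(u,r)$ is scanned from $u$, so $B(u,r+1)\subseteq L^+(u)$. Let $b$ be the vertex of $P$ at distance $r$ from $v$. Its distance from $u$ is $d-r\le r+1$, so $b\in L^+(u)\cap L_{i+1}(v)$. It follows that $X_i[w,b]\le r+(d-r)$ and $Y_i[w,v]\le d+r$.

By the claim, Line \ref{line:low} offers at most $d+2r$.
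\end{proof}

\paragraph{Time Complexity}
\begin{proof}
Phase 0 and the $O(\log n)$ hitting sets take $\tO{n^2}$ time by Lemmas \ref{lem:dhz} and \ref{lem:hit}.

In Phase 1, $G_t$ has at most $2nt$ edges and $|W_t|=O((n\log n)/t)$. The searches thus take $\tO{n^2}$ time. Moreover $|W_t|\le n^{1/2-\eps/4}$, so each of the $O(R^2\log n)$ products takes $\tO{n^2}$ time by Theorem \ref{thm:rect}.

In Phase 2, each truncated search takes $O(2^k\Delta)=O(n)$ time. For $i<k$, one pass over the pairs $u,b$ computes $X_i$ in $O(n^2)$ time, and $Y_i$ takes $O(|A_i|\cdot n\cdot2^{i+1})=O(n^2\log n)$ time. Each execution of Line \ref{line:low} takes $O(n^2)$ time.

It remains to implement Line \ref{line:search}. Let $S$ be the adjacency matrix of $G'$ plus the identity. It has at most $n\Delta\le n^{3/2+\eps}$ nonzero entries. Let $Z_j\in\{0,1\}^{V'\times A_k}$ indicate $\delta'(v,w)\le j$. It has $O(\Delta\log n)\le n^{1/2+\eps}$ columns, and $Z_{j+1}$ is the nonzero pattern of $SZ_j$. Hence $2R$ applications of Theorem \ref{thm:sparse} give $Y_k$ in $O(n^{2-\eps}\log n)$ time.
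\end{proof}

\section{Rectangular Products with Polylogarithmic Overhead}\label{sec:rect}

\rectthm*

\paragraph{High Level Overview}
We use tensor powers of order $N=\Theta(\log n)$, so we can afford to lose factors $\poly(N)$. We start from a list of independent scalar products, which has one output per multiplication. We then transform it a constant number of times. Each transformation preserves the number of outputs up to a factor $\poly(N)$, and the last one yields a matrix product.

The main construction of \cite{Ope26} separates $K$ blocks that share one set of variables. It loses a factor $5$, and is a degeneration of degree about $K^2$. Here $K$ is exponential in $N$. Removing the degeneration by interpolation is therefore too expensive. Taking a further tensor power amortizes the degree, but raises the factor $5$ to that power. Neither cost affects an exponent, while both are too large for us.

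We make two changes. Writing the block labels in base $\poly(N)$ reduces the degree to $\poly(N)$. Treating each digit with a product of two polynomials whose lengths differ by a factor $N$ reduces the loss per digit to $1+1/N$. The rest of the proof shows that the growth argument of \cite{Ope26} can be carried out using only steps that preserve the number of outputs.

\subsection{Efficient Simulations}

A \emph{tensor} is a trilinear form $T=\sum T_{ijk}x_iy_jz_k$ with rational coefficients. Its three lists of variables are its \emph{legs}, and may include unused variables. The first two legs are the \emph{inputs} and the third is the \emph{output}. We identify $T$ with the bilinear map whose $k$-th output is $\sum_{i,j}T_{ijk}x_iy_j$, and write $|T|$ for the number of outputs. We do not distinguish tensors that differ by an explicit renaming of variables within each leg.

The tensor $\mm{t}$ consists of $t$ independent scalar products. The tensor $\mm{a,k,b}$ is the product of an $a\times k$ matrix and a $k\times b$ matrix. Thus $\mm{1,1,L}=x\sum_{u\in[L]}y_uz_u$ and $\mm{1,L,1}=z\sum_{u\in[L]}x_uy_u$. The \emph{mirror image} of a tensor is obtained by exchanging its inputs. That of $\mm{a,k,b}$ is $\mm{b,k,a}$.

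A \emph{family} is a sequence $S=(S_N)$ of tensors whose leg dimensions are $e^{O(N)}$ and computable in $\poly(N)$ time. Polynomials in $N$ may depend on all fixed tensors and constants. A \emph{step} is a field operation or an operation on $O(N)$-bit indices.

\begin{definition}\label{def:sim}
A family $S$ {\bf simulates} a family $T$, written $S\succeq T$, if there is a polynomial $f$ such that the following hold for all large $N$.
\begin{enumerate}
\item Each leg of $T_N$ has at most $f(N)$ times the dimension of the same leg of $S_N$.
\item $T_N(x,y)=\sum_{j\le f(N)}\mathsf C_j\,S_N(\mathsf A_jx,\mathsf B_jy)$ for some rational matrices $\mathsf A_j,\mathsf B_j,\mathsf C_j$.
\item These matrices are defined modulo every prime $p>f(N)$. A single deterministic algorithm, given $N,p,j$, applies each of them to a vector over $\F_p$. Its number of steps is at most $f(N)$ times the dimension of the corresponding leg of $S_N$.
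\end{enumerate}
\end{definition}

The relation $\succeq$ is transitive, by composing the matrices. Also, $S\succeq T$ and $S'\succeq T'$ imply $S\otimes S'\succeq T\otimes T'$, by applying a Kronecker product one factor at a time. In both cases condition 1 bounds the length of the intermediate vectors. A simulation can also be mirrored.

For $\bv=(\tau,\rho,\kappa,\sigma)\ge0$, let $M[\bv]$ denote any family $\mm{t}\otimes\mm{a,k,b}$ whose parameters $t,a,k,b$ are computable in $\poly(N)$ time and lie within a factor $\poly(N)$ of $e^{\tau N},e^{\rho N},e^{\kappa N},e^{\sigma N}$ respectively. We only use coordinates in the field generated over $\Q$ by the logarithms of the positive integers, so such parameters exist. Any two choices simulate each other, by padding and cutting into $\poly(N)$ blocks. We have $M[\bv]\otimes M[\bw]=M[\bv+\bw]$. By copying inputs or setting them to zero,
\begin{equation}\label{eq:trivial}
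M[2\rho,0,0,0]\succeq M[0,\rho,0,\rho]
\qquad\text{and}\qquad
M[0,0,\kappa,0]\succeq M[0,0,0,0].
\end{equation}
The number of outputs of $M[\bv]$ has exponent $\out(\bv)=\tau+\rho+\sigma$.

Finally, define polynomial multiplication and its transpose by
\[
C(a,b)=\sum_{i\in[a],\,j\in[b]}x_iy_jz_{i+j},
\qquad
D(a,b)=\sum_{i\in[a],\,j\in[b]}x_iy_{i+j}z_j .
\]

\begin{lemma}\label{lem:interp}
Let $a,b,s\le\poly(N)$ be computable in $\poly(N)$ time. Then $\mm{(a+b-1)^s}\succeq C(a,b)^{\otimes s}$. The same holds with the legs of $C(a,b)$ in any order.
\end{lemma}
\begin{proof}
Put $\ell=a+b-1$. Let $\sum_k\lambda_{tk}X^k$ be the Lagrange polynomial of the point $t$ among the points of $[\ell]$. Then
\[
C(a,b)=\sum_{t\in[\ell]}\Big(\sum_it^ix_i\Big)\Big(\sum_jt^jy_j\Big)\Big(\sum_k\lambda_{tk}z_k\Big).
\]
The three coefficient matrices have both dimensions at most $\ell$, and are defined modulo every prime above $\ell$. Their $s$-th Kronecker powers, and the transposes of these powers, can be applied one factor at a time in $\poly(N)\cdot\ell^s$ steps \cite{Yat37}.
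\end{proof}

\subsection{Separating Blocks without Losing Outputs}

\begin{definition}\label{def:split}
Call one leg of $T$ shared and the other two private. We say that $T$ {\bf splits} into $T_1,\dots,T_r$ along the shared leg if, after invertible rational changes of variables on the private legs, the variables of each private leg can be partitioned into nonempty classes $1,\dots,r$ such that:
\begin{enumerate}
\item in every monomial, the class on one fixed private leg is at most the class on the other;
\item the restriction of $T$ to the whole shared leg and to class $i$ of both private legs is $T_i$.
\end{enumerate}
The parts may be listed in any order.
\end{definition}

The next lemma refines \cite[Proposition 3.1]{Ope26}, where the idea of weighting by the squared mismatch of labels originates. Vector labels with a squared norm go back to Behrend \cite{Beh46}, and interpolation to Bini \cite{Bin80}.

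\begin{lemma}\label{lem:separate}
Suppose that $T$ splits into $T_1,\dots,T_r$, with $r\ge2$. Fix an integer $c\ge2$ and positive rationals $\mu_i$ with sum $1$, and put $H=-\sum_i\mu_i\ln\mu_i$. Let $N_i=\lfloor\mu_iN\rfloor$ for $i<r$, let $N_r=N-\sum_{i<r}N_i$, and let $U_N=\bigotimes_iT_i^{\otimes N_i}$.
\begin{enumerate}[label=(\alph*)]
\item If the shared leg is the first input, then with $\sigma=(1+\frac1c)H$,
\[
T^{\otimes N}\otimes M[\sigma,0,0,0]\ \succeq\ U_N\otimes M[H,0,0,\sigma].
\]
\item If the shared leg is the output, then with $\kappa=(1-\frac1c)H$,
\[
T^{\otimes N}\otimes M[H,0,0,0]\ \succeq\ U_N\otimes M[H,0,\kappa,0].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Fixing the frequencies.}
Apply the changes of variables in each of the $N$ factors of $T^{\otimes N}$, one factor at a time. Every private variable now has a word of $N$ classes. Delete it unless each class $i$ occurs exactly $N_i$ times. In a surviving monomial, one word is coordinatewise at most the other and the two have the same sum. Hence they are equal. We obtain
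\[
T^{\otimes N}\succeq\sum_hT^{(h)},
\]
where $h$ ranges over the $K=N!/\prod_iN_i!$ surviving words. Each block $T^{(h)}$ is a copy of $U_N$. The blocks have disjoint private variables and a common shared leg. By Stirling's formula, $K$ is within a factor $\poly(N)$ of $e^{HN}$.

\medskip\noindent\textbf{Step 2: Attaching unbalanced polynomial products.}
Let $Q=N^c$, and let $s$ be the least integer with $Q^s\ge K$. Then $Q^s\le QK$, and $s\le N$ for large $N$. Identify each word $h$ with a distinct \emph{label} in $[Q]^s$, namely the base $Q$ digits of its lexicographic rank. Words and labels can be converted into each other in $\poly(N)$ time using multinomial coefficients.

Put $L=N^{c+1}$ in case (a), and $L=N^{c-1}$ in case (b). In both cases,
\begin{equation}\label{eq:lossless}
\max(Q,L)^s\le(Q+L-1)^s\le(1+1/N)^s\max(Q,L)^s\le e\cdot\max(Q,L)^s.
\end{equation}
Since $L^s=(Q^s)^{1\pm1/c}$, the family $\mm{(Q+L-1)^s}$ is $M[\sigma,0,0,0]$ in case (a) and $M[H,0,0,0]$ in case (b). By Lemma \ref{lem:interp}, the left side of the claim therefore simulates
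\[
\Big(\sum_hT^{(h)}\Big)\otimes C(Q,L)^{\otimes s},
\]
where we order the legs of $C(Q,L)$ so that its leg of dimension $Q$ joins the shared leg.

\medskip\noindent\textbf{Step 3: Matching the labels.}
Besides its original index, a shared variable now carries a vector $g\in[Q]^s$. A variable on one private leg carries a label $h$ and a vector $u\in[L]^s$. A variable on the other carries a label $h$ and a vector $u'\in[Q+L-1]^s$. In every monomial the two labels agree and $u'=u+g$. For a scalar $t\ne0$, multiply these three kinds of variables by
\[
t^{\,g\cdot g},\qquad t^{\,h\cdot h+2h\cdot u},\qquad t^{-2h\cdot u'}
\]
respectively. Each monomial is multiplied by $t^{\|g-h\|^2}$. The scaled tensor is thus a polynomial in $t$ of degree at most $sQ^2$. Its constant term is a linear combination of its values at $t=1,\dots,sQ^2+1$. These are $\poly(N)$ diagonal scalings, and every scaling factor and interpolation coefficient is computable in $\poly(N)$ steps modulo any prime above $sQ^2+1$. Passing to the constant term is therefore a simulation.

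The constant term consists of the monomials with $g=h$. Delete the shared variables for which $g$ is not a label, and the private variables with $u'-h\notin[L]^s$, since none of them occurs. Rename $u'$ as $u'-h$. The variables on all three legs now determine $h$, and within each block the two private legs carry equal vectors in $[L]^s$. So we have $K$ copies, on disjoint variables, of $U_N\otimes\mm{1,1,L^s}$ in case (a), and of $U_N\otimes\mm{1,L^s,1}$ in case (b). The renaming takes $\poly(N)$ steps per variable. This is the right side of the claim.
\end{proof}

\subsection{The Value of a Tensor}

Fix $\xi=\mu/2<1/4$, where $\mu$ is the constant in Theorem \ref{thm:rect}. For $\bv=(\tau,\rho,\kappa,\sigma)$, put $\val(\bv)=\kappa-\xi(\rho+\sigma)$. A product of shape $n\times k\times n$ has positive value when $k$ is polynomially larger than $n^\mu$.

\begin{definition}\label{def:value}
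A {\bf conversion} of a tensor $T$ is a pair $(\bv,\bw)$ with
\[
T^{\otimes N}\otimes M[\bv]\succeq M[\bw]
\qquad\text{and}\qquad
\out(\bw)=\out(\bv)+\ln|T|.
\]
Its {\bf profit} is $\val(\bw)-\val(\bv)$. Let $\phi(T)\in[-\infty,\infty]$ be the supremum of the profits of all conversions of $T$, and let $\psi(T)=\phi(T)+\xi\ln|T|$.
\end{definition}

Mirror images have the same $\psi$, because $\out$ and $\val$ are symmetric in $\rho$ and $\sigma$.

\begin{lemma}\label{lem:rules}
The following hold.
\begin{enumerate}
\item $\psi(T\otimes\mm{1,1,2})\le\psi(T)$ and $\psi(T\otimes\mm{1,2,1})\le\psi(T)+\ln2$.
\item If $T$ splits along its first input into parts with $\psi(T_i)\ge0$, then $|T|\,\psi(T)\ge\sum_i|T_i|\,\psi(T_i)$.
\item If $T$ splits along its output into parts with $\psi(T_i)\ge0$, then $e^{\psi(T)}\ge\sum_ie^{\psi(T_i)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A conversion $(\bv,\bw)$ of $T\otimes\mm{1,1,2}$ gives the conversion $(\bv+(0,0,0,\ln2),\bw)$ of $T$, whose profit is larger by $\xi\ln2$. A conversion of $T\otimes\mm{1,2,1}$ gives the conversion $(\bv+(0,0,\ln2,0),\bw)$ of $T$, whose profit is smaller by $\ln2$. The first tensor has $2|T|$ outputs and the second has $|T|$. This proves item 1.

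For the other items, choose a conversion $(\bv_i,\bw_i)$ of each $T_i$, with profit $\phi_i$. In the notation of Lemma \ref{lem:separate}, use the $i$-th conversion at index $N_i=\mu_iN+O(1)$ and take the tensor product. This gives
\begin{equation}\label{eq:parts}
U_N\otimes M\Big[\sum_i\mu_i\bv_i\Big]\succeq M\Big[\sum_i\mu_i\bw_i\Big].
\end{equation}

In item 2 the output is private, so $|T|=\sum_i|T_i|$. Take $\mu_i=|T_i|/|T|$. Then
\begin{equation}\label{eq:entropy}
H+\sum_i\mu_i\ln|T_i|=\ln|T|.
\end{equation}
By Lemma \ref{lem:separate}(a), \eqref{eq:parts} and \eqref{eq:entropy}, the vectors $(\sigma,0,0,0)+\sum_i\mu_i\bv_i$ and $(H,0,0,\sigma)+\sum_i\mu_i\bw_i$ form a conversion of $T$. Its profit is $\sum_i\mu_i\phi_i-\xi(1+\frac1c)H$. Taking the supremum over $c$ and the chosen conversions gives $\phi(T)\ge\sum_i\mu_i\phi(T_i)-\xi H$. Adding $\xi$ times \eqref{eq:entropy} gives $\psi(T)\ge\sum_i\mu_i\psi(T_i)$, as required.

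In item 3 we have $|T_i|=|T|$. For any choice of the $\mu_i$, Lemma \ref{lem:separate}(b) and \eqref{eq:parts} show that $(H,0,0,0)+\sum_i\mu_i\bv_i$ and $(H,0,\kappa,0)+\sum_i\mu_i\bw_i$ form a conversion of $T$. Its profit is $\sum_i\mu_i\phi_i+(1-\frac1c)H$. Let $c\to\infty$ and $\mu_i\to e^{\phi_i}/\sum_je^{\phi_j}$. This gives $\phi(T)\ge\ln\sum_ie^{\phi_i}$, and the claim follows by taking the supremum over the conversions.
\end{proof}

\subsection{A Profitable Conversion}

Items (ii) and (iii) below are the constructions of \cite[Lemmas 4.1 and 4.2]{Ope26}, the second with blocks of unequal sizes. We include proofs because we need them in the form of Definition \ref{def:split}.

\begin{lemma}\label{lem:splits}
Let $a,b,h\ge1$. Along the first input:
\begin{enumerate}[label=(\roman*)]
\item $C(a,b+1)$ splits into $C(a,b)$ and a single monomial;
\item if $b\ge2$, then $C(a,b)\otimes\mm{1,1,2}$ splits into $C(a,b-1)$ and $C(a,b+1)$;
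\item $C(a,2b+a+h-1)$ splits into $D(a,h)$ and two copies of $C(a,b)$.
\end{enumerate}
These three statements also hold with $C$ and $D$ exchanged. Along the output:
\begin{enumerate}[label=(\roman*),start=4]
\item if $a\ge2$, then $D(a,h)\otimes\mm{1,2,1}$ splits into $D(a-1,h)$ and $D(a+1,h)$;
\item $D(3a+h-1,h)$ splits into two copies of $D(a,h)$ and its mirror image.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), put $y_b$ and $z_{a+b-1}$ in class 1, and the other private variables in class 2. A class 2 variable $y_j$ meets only class 2 outputs.

For (ii), let $\mathcal P_b$ be the space of polynomials in $X$ of degree less than $b$. The tensor is the map
\[
\mathcal P_a\times\mathcal P_b^2\to\mathcal P_{a+b-1}^2,\qquad(f,(g_1,g_2))\mapsto(fg_1,fg_2).
\]
For $\ell\ge2$, the map $(g_1,g_2)\mapsto g_1+Xg_2$ sends $\mathcal P_\ell^2$ onto $\mathcal P_{\ell+1}$. Its kernel is $\{(Xg,-g):g\in\mathcal P_{\ell-1}\}$. For $\ell=b$ and $\ell=a+b-1$, choose a basis of $\mathcal P_\ell^2$ consisting of preimages of the monomials (class 1) and the pairs $(X^{j+1},-X^j)$ (class 2). Multiplication by $f$ maps kernel to kernel, so class 2 inputs affect only class 2 outputs. On the kernels the tensor is $C(a,b-1)$, and on the quotients it is $C(a,b+1)$.

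For (iii), cut the $y$ indices into consecutive intervals of lengths $b$, $a+h-1$, $b$. Cut the $z$ indices into consecutive intervals of lengths $a+b-1$, $h$, $a+b-1$. The first $y$ interval meets only the first $z$ interval, and the last meets only the last. Each of these pairs forms $C(a,b)$. Give them classes 2 and 3, and give the middle intervals class 1. The class 1 part is
\[
\sum_{i\in[a],\,j\in[h]}x_{a-1-i}\;y_{b+i+j}\;z_{a+b-1+j},
\]
which is $D(a,h)$ after renaming.

Exchanging the second and third legs exchanges $C$ with $D$ and fixes $\mm{1,1,2}$. This proves the exchanged statements. Finally, rotate the legs so that the first becomes the output. This turns $C(h,a)$ into $D(a,h)$, turns $D(h,a)$ into the mirror image of $D(a,h)$, and turns $\mm{1,1,2}$ into $\mm{1,2,1}$. Hence (ii) and (iii), applied to $C(h,a)$ and $C(h,3a+h-1)$, give (iv) and (v).
\end{proof}

\begin{lemma}\label{lem:profit}
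$\phi(\mm{1})>0$.
\end{lemma}

\begin{proof}
Suppose that $\phi(\mm{1})\le0$. Write $c(a,b)=\psi(C(a,b))$ and $d(a,h)=\psi(D(a,h))$. By mirroring, $c(a,b)=c(b,a)$.

\medskip\noindent\textbf{The values are finite.}
By Lemma \ref{lem:interp}, a conversion $(\bv,\bw)$ of $C(a,b)$ gives a conversion $(\bv+(\ln(a+b-1),0,0,0),\bw)$ of $\mm{1}$ with the same profit. Therefore
\begin{equation}\label{eq:upper}
c(a,b)\le\xi\ln(a+b-1).
\end{equation}
The tensors $C(a,1)=\mm{a,1,1}$ and $D(a,1)=\mm{1,a,1}$ are matrix products, and so is a single monomial once its unused variables are deleted. Their trivial conversions, with $\bv=0$, show that all three have $\psi\ge0$. By Lemma \ref{lem:splits}(i), Lemma \ref{lem:rules}(2) and induction, $c$ and $d$ are nonnegative. Then Lemma \ref{lem:splits}(iii) and \eqref{eq:upper} show that $d$ is finite as well.

\medskip\noindent\textbf{Increasing the second argument.}
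Fix $a$, and put $F(b)=(a+b-1)\,c(a,b)$ and $F^*(h)=h\,d(a,h)$. By Lemma \ref{lem:splits}(ii) and Lemma \ref{lem:rules}(1,2), we have $2F(b)\ge F(b-1)+F(b+1)$ for $b\ge2$, and likewise for $F^*$. So both sequences have nonincreasing increments. Now let $h=a+b-1$. Lemma \ref{lem:splits}(iii) and its exchanged version give
\[
F(b+2h)\ge2F(b)+F^*(h),\qquad F^*(3h)\ge2F^*(h)+F(b).
\]
In each sequence, the first of these $2h$ increments is at least their average. Hence both $F(b+1)-F(b)$ and $F^*(h+1)-F^*(h)$ are at least
\[
\frac{F(b)+F^*(h)}{2h}=\frac{c(a,b)+d(a,h)}2.
\]
In other words, for $h=a+b-1$ we have, coordinatewise,
\begin{equation}\label{eq:mix}
\begin{pmatrix}c(a,b+1)\\ d(a,h+1)\end{pmatrix}
\ge W_h\begin{pmatrix}c(a,b)\\ d(a,h)\end{pmatrix},
\qquad
W_h=\frac1{2h+2}\begin{pmatrix}2h+1&1\\1&2h+1\end{pmatrix}.
\end{equation}

\medskip\noindent\textbf{Increasing the first argument.}
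Fix $h$, and put $J(a)=e^{d(a,h)}$. By Lemma \ref{lem:splits}(iv,v) and Lemma \ref{lem:rules}(1,3), $J$ has nonincreasing increments and $J(3a+h-1)\ge3J(a)$. Thus $J(a+1)-J(a)\ge2J(a)/(2a+h-1)$. For $h=2a$ this gives
\begin{equation}\label{eq:gain}
d(a+1,2a)\ge d(a,2a)+\ln\frac{4a+1}{4a-1}\ge d(a,2a)+\frac1{2a}.
\end{equation}

\medskip\noindent\textbf{Combining the two.}
Let $\mathbf x_a=(c(a,a),d(a,2a-1))^\top$, $\mathbf e=(1,1)^\top$ and $\mathbf f=(-1,1)^\top$. Apply \eqref{eq:mix} at $(a,a)$. Next use $c(a,a+1)=c(a+1,a)$ and \eqref{eq:gain}. Then apply \eqref{eq:mix} at $(a+1,a)$. The matrices $W_h$ are nonnegative, so
\[
\mathbf x_{a+1}\ge W_{2a}\Big(W_{2a-1}\mathbf x_a+\frac{\mathbf e+\mathbf f}{4a}\Big).
\]
We have $W_h\mathbf e=\mathbf e$ and $W_h\mathbf f=\frac h{h+1}\mathbf f$. Starting from $\mathbf x_1\ge0$, induction gives
\[
\mathbf x_a\ge\Big(\sum_{i=1}^{a-1}\frac1{4i}\Big)\mathbf e+\frac{a-1}{4a-2}\,\mathbf f,
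\]
because $\frac{2a}{2a+1}\big(\frac{2a-1}{2a}\cdot\frac{a-1}{4a-2}+\frac1{4a}\big)=\frac a{4a+2}$. In particular, $c(a,a)\ge\frac14\ln a-\frac14$. Since $\xi<\frac14$, this contradicts \eqref{eq:upper} for large $a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rect}}

A conversion needs an initial supply $M[\bv]$. We build this supply once and reuse it a constant number of times, as in the proof of Sch\"onhage's asymptotic sum inequality \cite{Sch81}.

\paragraph{Construction}
\begin{proof}
By Lemma \ref{lem:profit}, there is a simulation $M[\bv]\succeq M[\bw]$ with $\out(\bw)=\out(\bv)$ and $\val(\bw)>\val(\bv)$. Call a vector \emph{symmetric} if its second and fourth coordinates agree. After tensoring the simulation with its mirror image, we may assume that $\bv$ and $\bw$ are symmetric. Then
\[
\bw-\bv=(-2\rho,\rho,\kappa,\rho)\qquad\text{with}\qquad\kappa>2\xi\rho=\mu\rho.
\]
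Condition 1 of Definition \ref{def:sim}, applied to the first input, gives $-2\rho+\rho+\kappa\le0$. So $\mu\rho<\kappa\le\rho$. As $0<\mu<1$, both $\rho$ and $\kappa$ are positive.

Call a vector $\mathbf u$ \emph{reachable} if $M[\out(\mathbf u),0,0,0]\succeq M[\mathbf u]$. Sums and mirror images of reachable vectors are reachable. By Lemma \ref{lem:splits}(iii), $C(2,4)$ splits along its first input into $\mm{1,2,1}$ and two copies of $\mm{2,1,1}$. Apply Lemma \ref{lem:separate}(a) with $c=2$ and frequencies $(\frac15,\frac25,\frac25)$, so that $H=\ln5-\frac45\ln2$ and $\sigma=\frac32H$. Together with Lemma \ref{lem:interp}, it gives
\[
M[\ln5+\sigma,0,0,0]\succeq C(2,4)^{\otimes N}\otimes M[\sigma,0,0,0]\succeq M[H,\tfrac45\ln2,\tfrac15\ln2,\sigma].
\]
The last vector is thus reachable, and all its coordinates are positive. Adding its mirror image and taking an integer multiple, we obtain a symmetric reachable vector $\mathbf u\ge\bv$.

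For an integer $j$, define
\[
\mathbf u_i=\mathbf u+\big(2(j-i)\rho,\ i\rho,\ i\kappa,\ i\rho\big),\qquad0\le i\le j.
\]
The vector $\mathbf u_0$ is reachable, and $\out(\mathbf u_i)$ does not depend on $i$. Since $\mathbf u_i\ge\bv$, for $i<j$ we have
\[
M[\mathbf u_i]=M[\bv]\otimes M[\mathbf u_i-\bv]\succeq M[\bw]\otimes M[\mathbf u_i-\bv]=M[\mathbf u_{i+1}].
\]
So $\mathbf u_j$ is reachable. Put $\nu=j\rho+\out(\mathbf u)/2$. Using \eqref{eq:trivial} on the coordinates of $\mathbf u$, we conclude that
\begin{equation}\label{eq:final}
M[2\nu,0,0,0]\succeq M[\mathbf u_j]\succeq M[0,\nu,j\kappa,\nu].
\end{equation}
As $j\to\infty$, the ratio $j\kappa/\nu$ tends to $\kappa/\rho>\mu$. Fix a constant $j$ with $j\kappa>\mu\nu$.
\end{proof}

\paragraph{Time Complexity}
\begin{proof}
The simulation \eqref{eq:final}, including its algorithm and its polynomial $f$, depends only on $\mu$. Given $n$, take $N=(\ln n)/\nu+O(1)$. Our prime satisfies $p>n>f(N)$. After padding and cutting into blocks, the desired product consists of $\poly(N)$ instances of the right side of \eqref{eq:final}. Each instance takes $\poly(N)$ evaluations of the left side, together with the linear maps of the simulation. The left side consists of at most $e^{2\nu N}\poly(N)$ scalar products, and each linear map takes $e^{2\nu N}\poly(N)$ steps. The total time is $n^2\,\poly(N)=\tO{n^2}$.
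\end{proof}

\section{Sparse Products past the Square Root}\label{sec:sparse}

\sparsethm*

\paragraph{High Level Overview}
We cut the matrices into $n^{O(\eta)}$ blocks, for a small constant $\eta$, and apply a bilinear identity to the blocks. The identity has two kinds of terms. The \emph{dense} terms are fewer, by a factor $n^{\Omega(\eta)}$, than the blocks of the sparse matrix. We evaluate them by fast matrix multiplication. Their shapes exceed the square root threshold by a factor $n^{O(\eta)}$, which costs only $n^{O(\eta^2)}$ by Theorem \ref{thm:uzn}. The \emph{sparse} terms are numerous, but each block of the sparse matrix occurs in few of them. We evaluate them naively.

\subsection{An Identity with Few Dense Terms}

The following lemma restates the counting argument of Alman and Vassilevska Williams \cite{AV26} for powers of Sch\"onhage's identity \cite{Sch81}. We prove it in the form that we use.

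\begin{lemma}\label{lem:identity}
For every positive multiple $m$ of $4$, there are an integer $q\le2^{32m}$, disjoint sets $\mathcal D$ and $\mathcal S$, and linear forms $f_\tau,g_\tau,h_\tau$ with integer coefficients such that
\[
\sum_{a,b\in[q]}\ \sum_{i\in[4^m]}x_{ai}\,y_{bi}\,s_{ab}=\sum_{\tau\in\mathcal D\cup\mathcal S}f_\tau(x)\,g_\tau(y)\,h_\tau(s)
\]
and the following hold.
\begin{enumerate}
\item $|\mathcal D|+|\mathcal S|\le2^{64m}$, and the identity can be written down in $2^{128m}\poly(m)$ time.
\item $|\mathcal D|\le8q^2\,2^{-m/4}$.
\item Each variable $s_{ab}$ occurs in at most $4^m\,2^{-m/5}$ of the forms $h_\tau$ with $\tau\in\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take \emph{outer} variables $x_i,y_j,s_{ij}$ for $1\le i,j\le3$, and \emph{inner} variables $s_0$ and $x'_{ij},y'_{ij}$ for $1\le i,j\le2$. Extend $x'$ to a $3\times3$ array whose third column is zero and whose columns sum to zero. Extend $y'$ to a $3\times3$ array whose third row is zero and whose rows sum to zero. Expanding gives Sch\"onhage's identity
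\begin{multline*}
\sum_{i,j\le3}(x_i+x'_{ij})(y_j+y'_{ij})(s_{ij}+s_0)-\Big(\sum_ix_i\Big)\Big(\sum_jy_j\Big)s_0\\
=\sum_{i,j\le3}x_iy_js_{ij}+s_0\sum_{i,j\le2}x'_{ij}y'_{ij}+\sum_{i,j\le3}s_{ij}\big(x_iy'_{ij}+x'_{ij}y_j+x'_{ij}y'_{ij}\big).
\end{multline*}
Name the ten terms on the left by the nine pairs $(i,j)$ and the symbol $0$.

Take the tensor power of order $L=19m$, and set to zero every variable that does not have exactly $m$ inner positions. On the right side of the identity, $s_0$ occurs only with inner variables. In a surviving monomial, the inner positions of the $s$ variable are therefore among those of each of the other two variables. The three sets have the same size, so they coincide. In particular, the last sum on the right contributes nothing. What remains is, for each of the $K=\binom Lm$ sets of positions, a copy of $\mm{3^{L-m},4^m,3^{L-m}}$ on its own variables.

Arrange $K_0^2$ of these copies in a square grid, where $K_0=\lfloor\sqrt K\rfloor$, and set the others to zero. Identify the $x$ variables along each row and the $y$ variables along each column. This yields the left side of the lemma with $q=K_03^{L-m}$, and each $s_{ab}$ is a single variable of the tensor power. We have
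\[
q^2\le K9^{L-m}\le10^L\le2^{64m}\qquad\text{and}\qquad K9^{L-m}\le4q^2.
\]
The power has $10^L$ terms and at most $10^L$ variables on each leg. Each of its coefficients is a product of $L$ numbers in $\{0,\pm1\}$. This proves item 1.

A term of the power is a word of $L$ names. A variable $s_{ab}$ occurs in a term only if, at each of the $L-m$ outer positions of the variable, the term has the matching pair $(i,j)$. So terms with more than $m$ zeros vanish. Say that a term has \emph{order} $d\ge0$ if it has $m-d$ zeros. Let $\mathcal D$ consist of the terms of order at least $m/4$, and let $\mathcal S$ consist of those of smaller order.

There are $\binom L{m-d}9^{L-m+d}$ terms of order $d$. For $d=0$ this is at most $4q^2$. Increasing $d$ by one multiplies it by $9(m-d)/(L-m+d+1)\le1/2$. Summing over $d\ge m/4$ proves item 2.

A fixed $s_{ab}$ occurs in at most $\binom md9^d$ terms of order $d$. Finally,
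\[
\sum_{d<m/4}\binom md9^d\le2^m9^{m/4}=4^m(\sqrt3/2)^m\le4^m2^{-m/5},
\]
which proves item 3.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sparse}}

\paragraph{Algorithm}
Let $S$ be the sparse matrix and $Y$ the dense matrix. Put $\eta=40\eps=4\cdot10^{-5}$. Let $m$ be the largest multiple of $4$ with $2^m\le n^\eta$, so that $2^m=\Theta(n^\eta)$, and construct the identity of Lemma \ref{lem:identity}. Put
\[
n'=\lceil n/q\rceil,\qquad k'=\lceil n^{1/2+\eps}/4^m\rceil.
\]
After padding, cut $S$ into $n'\times n'$ blocks $S_{ab}$ and $Y$ into $n'\times k'$ blocks $Y_{bi}$, where $a,b\in[q]$ and $i\in[4^m]$. For each term $\tau$, substitute the blocks into $h_\tau$ and $g_\tau$, and compute
\[
P_\tau=h_\tau(S)\,g_\tau(Y).
\]
For $\tau\in\mathcal D$, use fast rectangular matrix multiplication. For $\tau\in\mathcal S$, keep $h_\tau(S)$ as a list of nonzero entries and multiply naively. Output $\sum_\tau f_{\tau,ai}P_\tau$ as block $(a,i)$ of the product, where $f_{\tau,ai}$ is the coefficient of $x_{ai}$ in $f_\tau$.

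\paragraph{Correctness}
\begin{proof}
Comparing the coefficients of $x_{ai}$ in Lemma \ref{lem:identity} gives $\sum_bs_{ab}y_{bi}=\sum_\tau f_{\tau,ai}h_\tau(s)g_\tau(y)$. This identity is bilinear, so it remains true for matrix blocks. Its left side then becomes block $(a,i)$ of $SY$.
\end{proof}

\paragraph{Time Complexity}
\begin{proof}
Constructing the identity takes $\tO{n^{128\eta}}$ time. For one term $\tau$, forming the list $h_\tau(S)$, forming $g_\tau(Y)$, and adding multiples of $P_\tau$ to all output blocks take $\tO{n^{3/2+\eps}}$ time. Over all terms this is $\tO{n^{3/2+\eps+64\eta}}=O(n^{1.51})$.

\medskip\noindent\textbf{Sparse terms.}
By item 3 of Lemma \ref{lem:identity}, the lists for $\tau\in\mathcal S$ have at most $n^{3/2+\eps}4^m2^{-m/5}$ entries in total. Each entry costs $O(k')$ time. The total is
\[
O\big(n^{2+2\eps-\eta/5}\big)=O\big(n^{2-6\eps}\big).
\]

\medskip\noindent\textbf{Dense terms.}
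Put $t=32\eta$. Then $n'\ge n^{1-t}$ and $(1-t)(\frac12+t)\ge\frac12$. As $\eps<2\eta$, we get $k'\le n^{1/2}\le(n')^{1/2+t}$. By Theorem \ref{thm:uzn},
\[
\omega(1,1,\tfrac12+t)\le2+2048\eta^2<2+\eta/10.
\]
Each dense term thus takes $O((n')^{2+\eta/10})$ time, including the time to write $h_\tau(S)$ as a full matrix. By item 2 of Lemma \ref{lem:identity} and $qn'\le2n$, the total is
\[
O\big(q^22^{-m/4}(n')^{2+\eta/10}\big)=O\big(n^{2-\eta/4+\eta/10}\big)=O\big(n^{2-6\eps}\big).
\]
All contributions are $O(n^{2-\eps})$. This proves Theorem \ref{thm:sparse}, and completes the proof of Theorem \ref{thm:main}.
\end{proof}

\end{document}
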